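\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}

\def\R{{\mathbb R}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\Var{{\rm Var}}
\def\Med{{\rm Med}}
\def\Id{{\rm Id}}
\def\Net{{\mathcal N}}

\title{Low-degree polynomials, and a short proof of randomized Dvoretzky's theorem in the $\ell$-position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
K.~Tikhomirov proved that if a convex body $B\subset\R^n$ is in the $\ell$-position and its norm has a
$1$-unconditional basis, then most sections of $B$ of dimension $c\varepsilon\log n/\log\frac1\varepsilon$
are $(1+\varepsilon)$-spherical. We give a short proof that makes no use of the basis.
The theorem therefore holds for every origin-symmetric body in the $\ell$-position, as he conjectured.
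The starting point is that the gradient of the norm at a Gaussian point has second moment at most $1/n$ in
every direction. Sudakov's inequality and the comparison of moments of Gaussian polynomials
turn this into a bound on the variance.
\end{abstract}

\section{Introduction}

The norm of a Gaussian vector often fluctuates much less than its Lipschitz constant suggests.
The maximum norm is the standard example of this effect, known as {\it superconcentration} \cite{Chatterjee}.
The purpose of this note is to give a short proof that a norm in the $\ell$-position is always at least as
concentrated as the maximum norm, and to deduce the corresponding form of Dvoretzky's theorem.

Let $B\subset\R^n$ be an origin-symmetric convex body with norm $\|\cdot\|_B$, and let $B_2^n$ be the Euclidean
unit ball. A section $B\cap E$ is called {\it $(1+\varepsilon)$-spherical} if
$\lambda B_2^n\cap E\subset B\cap E\subset(1+\varepsilon)\lambda B_2^n\cap E$ for some $\lambda>0$.
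V.~Milman's version \cite{Milman} of Dvoretzky's theorem \cite{Dvoretzky}, refined by Y.~Gordon \cite{Gordon} and
G.~Schechtman \cite{Schechtman89}, shows that in John's position most sections of dimension
$c\varepsilon^2\log n$ have this property. K.~Tikhomirov \cite{T} showed that the factor $\varepsilon^2$ is optimal
for John's position, and proposed to use the $\ell$-position instead.

With $G$ a standard Gaussian vector in $\R^n$, the body $B$ is {\it in the $\ell$-position} if
$\Exp\|G\|_B^2=1$ and every linear map $U$ with $\Exp\|UG\|_B^2\leq1$ has $|\det U|\leq 1$.
By homogeneity, this is the same as
\begin{equation}\label{eq: position}
\Exp\|G\|_B^2=1\qquad\mbox{and}\qquad \Exp\|UG\|_B^2\geq|\det U|^{2/n}\quad\mbox{for all }U\in\R^{n\times n}.
\end{equation}
We prove the following.

\begin{theor}[{\bf Randomized Dvoretzky's theorem in the $\ell$-position}]\label{th: main}
There is a universal constant $c>0$ such that the following holds. Suppose that $B\subset\R^n$ is an
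origin-symmetric convex body in the $\ell$-position, $\varepsilon\in(0,1/2]$, and
$1\leq k\leq c\varepsilon\log n/\log\frac1\varepsilon$. Then a Haar-distributed $k$-dimensional subspace $E$ satisfies
$$\Prob\big\{B\cap E\mbox{ is $(1+\varepsilon)$-spherical}\big\}\geq 1-2n^{-c\varepsilon}.$$
\end{theor}

The main result of \cite{T} (Theorem~3 there) is this statement under the additional assumption that
$\|\cdot\|_B$ has a $1$-unconditional basis. The general statement is conjectured in the same paper.
The order of $k$ is optimal for the cube \cite{Schechtman07,T14}.

We know of two earlier proofs of the unconditional case. Both apply Talagrand's $L_1$--$L_2$ inequality
\cite{Talagrand} in the coordinates provided by the basis.
The original proof passes to a smooth body, shows that the basis is orthogonal, bounds the Lipschitz constant of the norm,
splits the partial derivatives into flat and spiky parts, and obtains the lower tail from the B-theorem of \cite{CEFM}.
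G.~Paouris and P.~Valettas \cite[Section~2]{PV} found a shorter proof, based on exponential moments and
Chebyshev's association inequality. In the $\ell$-position it still relies on the Lipschitz bound
\cite[Proposition~16]{T} and on a small-ball estimate.
Using the Borsuk--Ulam and Alon--Milman theorems, they also showed that every symmetric body has {\it some}
position with the same concentration, and asked whether a classical position would do.
For the mere existence of almost spherical sections, B.~Klartag and S.~Moshe \cite{KM} recently obtained a far better
dependence on $\varepsilon$, by sampling $E$ from a distribution adapted to the body.

\bigskip

The proof below needs none of the steps just listed. It has no case distinctions, and it treats the two tails together.
Its only substantial inputs are two textbook facts: Sudakov's inequality and the comparison of moments of Gaussian
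polynomials. The second is a form of hypercontractivity, which also underlies Talagrand's inequality.
Theorem~\ref{th: main} follows by standard arguments from one variance estimate.

\begin{prop}\label{p: variance}
Let $n\geq2$, let $B\subset\R^n$ be an origin-symmetric convex body in the $\ell$-position, and let
$-\infty\leq s<t\leq\infty$. Then the truncated norm $u:=\min(\max(\|\cdot\|_B,s),t)$ satisfies
$$\Var\big(u(G)\big)\leq\frac{C_1}{\log^2 n}\,\Prob\big\{s<\|G\|_B<t\big\}+2n^{-1/4},$$
where $C_1>0$ is a universal constant.
\end{prop}

The idea is to pair the gradient of the norm with its own low-degree part $V$.
The gradient takes values in the polar body, which has small nets by Sudakov's inequality.
For each point $y$ of a net, $\langle y,V\rangle$ is a polynomial, and the $\ell$-position makes its $L_2$-norm at most
$n^{-1/2}$. This leaves enough room for a union bound over the net.

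Several parts of this scheme are borrowed. Bounding low-degree components by hypercontractivity goes back to
J.~Kahn, G.~Kalai and N.~Linial \cite{KKL} and to M.~Talagrand \cite{Talagrand}.
S.~Chatterjee \cite{Chatterjee} and K.~Tanguy \cite{Tanguy} combined hypercontractivity with a covering of the index set to
study Gaussian maxima. The first variation in Lemma~\ref{l: gradient} is the usual isotropy condition for
an extremal position (\cite{GiM}, \cite[Lemma~14]{T}). In Section~\ref{s: dvoretzky} we use the iteration of
M.~Gromov and V.~Milman \cite{GrM} and Milman's net argument.
What appears to be new is the use of the covariance bound of Lemma~\ref{l: gradient},
together with a net whose size depends on the degree, in place of coordinates.

\section{Notation and preliminaries}

Logarithms are natural. Functions on $\R^n$ are evaluated at $G$ and regarded as random variables, so that
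$\|h\|_{L_q}=(\Exp|h(G)|^q)^{1/q}$. The Euclidean norm is $\|\cdot\|_2$.

\subsection{Two Gaussian inequalities}

\begin{theor}[{Sudakov's inequality; see \cite[Theorem~3.18]{LT}}]\label{th: sudakov}
There is a universal constant $C_0>0$ with the following property. If $T\subset\R^n$ is compact,
$\Exp\max_{y\in T}\langle y,G\rangle\leq1$ and $L>0$, then there is a set $\Net\subset T$ with $|\Net|\leq e^L$
such that each point of $T$ is within Euclidean distance $C_0/\sqrt L$ of $\Net$.
\end{theor}

\begin{theor}[{Moments of polynomials; \cite{Nelson}, see \cite[Chapter~5]{Janson}}]\label{th: moments}
If $h$ is a polynomial on $\R^n$ of degree at most $d$ and $q\geq2$, then
$\|h\|_{L_q}\leq(q-1)^{d/2}\|h\|_{L_2}$.
\end{theor}

\subsection{The gradient}

Let $B^\circ:=\{y:\,|\langle y,x\rangle|\leq\|x\|_B\mbox{ for all }x\}$ be the polar body.
Since a norm is Lipschitz, its gradient $Y$ at the point $G$ exists almost surely. The triangle inequality and homogeneity give
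\begin{equation}\label{eq: gradient}
Y\in B^\circ\qquad\mbox{and}\qquad\langle Y,G\rangle=\|G\|_B.
\end{equation}

For $d\geq1$, let $\Pi_d$ be the orthogonal projection in the Gaussian $L_2$-space onto the polynomials of degree less than $d$.
It acts on vector-valued functions coordinatewise. Every Lipschitz function $u$ satisfies
\begin{equation}\label{eq: hermite}
\Var(u)=\sum_{d=1}^\infty\frac{\Exp\|\Pi_d\nabla u\|_2^2}{d(d+1)}.
\end{equation}
To see this, expand $u=\sum_\alpha\widehat u(\alpha)h_\alpha$ in orthonormal Hermite polynomials.
Integration by parts gives $\widehat{\partial_iu}(\alpha)=\sqrt{\alpha_i+1}\,\widehat u(\alpha+e_i)$, so
$\Exp\|\Pi_d\nabla u\|_2^2=\sum_{1\leq|\alpha|\leq d}|\alpha|\,\widehat u(\alpha)^2$.
Now use $\sum_{d\geq j}\frac1{d(d+1)}=\frac1j$.

\section{A property of the $\ell$-position}

The extremality in \eqref{eq: position} is used only in the next lemma.

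\begin{lemma}\label{l: gradient}
If $B$ is in the $\ell$-position, then $\Exp\langle Y,y\rangle^2\leq1/n$ for all $y\in B^\circ$.
\end{lemma}
\begin{proof}
For $y\in B^\circ$ we have $\|y\|_2^2=\Exp\langle y,G\rangle^2\leq\Exp\|G\|_B^2=1$.
Hence it suffices to show that $\Exp\langle Y,\theta\rangle^2\leq1/n$ for every unit vector $\theta$.

For $r>-1$, let $U_r$ multiply $\theta$ by $\sqrt{1+r}$ and fix $\theta^\perp$, and put $a(r):=\Exp\|U_rG\|_B^2$.
The norm is Lipschitz and almost surely differentiable at $G$, so $a'(0)$ exists by dominated convergence.
By \eqref{eq: position}, $a(r)\geq(1+r)^{1/n}$, with equality at $r=0$. Therefore $a'(0)=1/n$.

If $r>0$, then $U_rG$ has the same law as $G+\sqrt r\,g\theta$, where $g$ is a standard Gaussian variable independent of $G$.
By \eqref{eq: gradient},
$$a(r)\geq\Exp\big\langle Y,G+\sqrt r\,g\theta\big\rangle^2
=\Exp\big(\|G\|_B+\sqrt r\,g\langle Y,\theta\rangle\big)^2=1+r\,\Exp\langle Y,\theta\rangle^2.$$
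Letting $r\to0$, we get $\Exp\langle Y,\theta\rangle^2\leq a'(0)=1/n$.
\end{proof}

\section{The variance of the truncated norm}

\begin{proof}[Proof of Proposition~\ref{p: variance}]
Let $\chi$ be the indicator of the event $\{s<\|G\|_B<t\}$, and let $p:=\Exp\chi$.
Level sets of a norm have measure zero, so $\nabla u=\chi Y$ almost surely. Fix $d\geq1$ and put
$$V:=\Pi_d(\chi Y),\qquad S:=\Exp\|V\|_2^2,\qquad q:=1+n^{1/(4d)},\qquad L:=\frac{q\log n}{8}.$$
Since $\Exp\max_{y\in B^\circ}\langle y,G\rangle=\Exp\|G\|_B\leq1$, Theorem~\ref{th: sudakov} provides a
$(C_0/\sqrt L)$-net $\Net\subset B^\circ$ with $|\Net|\leq e^L$.
As $\Pi_d$ is an orthogonal projection, $S=\Exp\,\chi\langle Y,V\rangle$.
Replacing $Y\in B^\circ$ by a nearest point of $\Net$, we obtain
\begin{equation}\label{eq: pairing}
S\leq\frac{C_0}{\sqrt L}\,\Exp\big(\chi\|V\|_2\big)+\Exp\max_{y\in\Net}|\langle y,V\rangle|.
\end{equation}
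By the Cauchy--Schwarz inequality, the first term is at most $C_0\sqrt{pS/L}\leq \frac S2+\frac{C_0^2p}{2L}$.
For the second, note that $\langle y,V\rangle=\Pi_d(\chi\langle y,Y\rangle)$ is a polynomial of degree less than $d$,
whose $L_2$-norm is at most $n^{-1/2}$ by Lemma~\ref{l: gradient}. Theorem~\ref{th: moments} gives
$$\Exp\max_{y\in\Net}|\langle y,V\rangle|\leq\Big(\sum_{y\in\Net}\Exp|\langle y,V\rangle|^q\Big)^{1/q}
\leq e^{L/q}(q-1)^{d/2}n^{-1/2}=n^{-1/4},$$
because $e^{L/q}=(q-1)^{d/2}=n^{1/8}$. Thus \eqref{eq: pairing} yields
$$\Exp\|\Pi_d\nabla u\|_2^2=S\leq\frac{C_0^2p}{L}+2n^{-1/4}\leq\frac{8C_0^2p}{\log n}\,n^{-1/(4d)}+2n^{-1/4}.$$
Insert this into \eqref{eq: hermite}. The weights $\frac1{d(d+1)}$ sum to one, and
$$\sum_{d=1}^\infty\frac{n^{-1/(4d)}}{d(d+1)}\leq\sum_{d=1}^\infty\int_{1/(d+1)}^{1/d}n^{-x/4}\,dx\leq\frac4{\log n}.$$
This proves the proposition with $C_1=32C_0^2$.
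\end{proof}

\section{The randomized Dvoretzky theorem}\label{s: dvoretzky}

We first pass from the variance to deviations. For unconditional norms, the next statement is \cite[Theorem~22]{T}.

\begin{theor}\label{th: deviations}
There is a universal constant $c_1\in(0,1)$ such that, for every origin-symmetric convex body $B\subset\R^n$ in the
$\ell$-position and every $\varepsilon\in(0,1/2]$, the median $M:=\Med\|G\|_B$ satisfies
$$\Prob\big\{\big|\|G\|_B-M\big|\geq\varepsilon M\big\}\leq2n^{-c_1\varepsilon}.$$
\end{theor}
\begin{proof}
For bounded $n$ the right-hand side exceeds one when $c_1$ is small, so we may take $n$ large.
Write $\xi:=\|G\|_B$. Without truncation, Proposition~\ref{p: variance} gives $\Var(\xi)=O(\log^{-2}n)$.
Since $\Exp\xi^2=1$, Chebyshev's inequality shows that $M\geq1/2$.

Put $\eta:=2\sqrt{C_1}/\log n$ and $\beta:=2n^{-1/4}\eta^{-2}$, and let $u$ be the truncation of the norm to $[s,s+\eta]$.
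With $G'$ an independent copy of $G$,
$$\Var(u)=\tfrac12\Exp\big(u(G)-u(G')\big)^2\geq\eta^2\,\Prob\{\xi\leq s\}\,\Prob\{\xi\geq s+\eta\}.$$
Proposition~\ref{p: variance} therefore implies, for every $s\in\R$,
$$\Prob\{\xi\leq s\}\,\Prob\{\xi\geq s+\eta\}\leq\tfrac14\,\Prob\{s<\xi<s+\eta\}+\beta.$$
For an integer $j\geq0$, apply this with $s=M+j\eta$ and with $s=M-(j+1)\eta$.
Each time, one factor on the left is at least $1/2$. Adding the two inequalities, we see that
$p_j:=\Prob\{|\xi-M|\geq j\eta\}$ satisfies $p_{j+1}\leq p_j/2+4\beta$. By induction,
$$p_j\leq2^{-j}+8\beta\leq2^{-j}+n^{-1/5}.$$
Choose $j:=\lfloor\varepsilon/(2\eta)\rfloor$, so that $j\eta\leq\varepsilon M$. For a small universal $c_1$, the probability
in the theorem is then at most $\min(1,3n^{-2c_1\varepsilon})\leq2n^{-c_1\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: main}]
Set $c:=c_1/200$ and $\delta:=\varepsilon/20$. Realize $E$ as the range of an $n\times k$ matrix $\Gamma$ with independent
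standard Gaussian entries, and fix a $\delta$-net of $S^{k-1}$ with at most $(3/\delta)^k$ points.
For each unit vector $x$, the vector $\Gamma x$ is standard Gaussian. By Theorem~\ref{th: deviations}, outside an event of probability
$2(3/\delta)^kn^{-c_1\delta}$ we have $\big|\|\Gamma x\|_B-M\big|\leq\delta M$ at all points of the net.
In that case the maximum $A$ and the minimum $A'$ of $\|\Gamma x\|_B$ on $S^{k-1}$ satisfy
$$A\leq(1+\delta)M+\delta A,\qquad A'\geq(1-\delta)M-\delta A,$$
and so $A/A'\leq(1+\delta)/(1-3\delta)\leq1+\varepsilon/4$.

The same argument applies to $\|\Gamma x\|_2$, because the ball $\sqrt n\,B_2^n$ satisfies \eqref{eq: position} by the
inequality between the arithmetic and geometric means. When both conclusions hold, the ratio $\|z\|_B/\|z\|_2$ varies over
$E\setminus\{0\}$ by a factor of at most $(1+\varepsilon/4)^2\leq1+\varepsilon$. This means that $B\cap E$ is
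$(1+\varepsilon)$-spherical. Since $k\geq1$ and $240\leq\varepsilon^{-8}$, the probability of failure is at most
$$4(60/\varepsilon)^kn^{-10c\varepsilon}\leq\varepsilon^{-9k}n^{-10c\varepsilon}\leq n^{-c\varepsilon}.\qedhere$$
\end{proof}

\section{Remarks and open questions}

\begin{itemize}

\item The dimension enters the proof of Proposition~\ref{p: variance} only through Lemma~\ref{l: gradient}.
The same proof thus applies to any norm with $\Exp\|G\|_B^2=1$ whose gradient satisfies
$\Exp\langle Y,y\rangle^2\leq\delta\leq1/2$ for all $y\in B^\circ$, and gives
$\Var(\|G\|_B)\leq C/\log^2\frac1\delta$ with a universal constant $C$.

\item In \cite{T}, the main theorem is reached through an intermediate result (Theorem~4 there), which compares the variance
of $\|G\|_B^p$ with the mean square of its gradient. Our argument bypasses that comparison and does not reprove it.
We do not know whether it remains true without an unconditional basis.

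\end{itemize}

\begin{thebibliography}{99}

\bibitem{Chatterjee}
S.~Chatterjee, {\it Superconcentration and Related Topics}, Springer, 2014.

\bibitem{CEFM}
D.~Cordero-Erausquin, M.~Fradelizi and B.~Maurey, The (B) conjecture for the Gaussian measure of dilates of symmetric convex
sets and related problems, J. Funct. Anal. {\bf 214} (2004), 410--427.

\bibitem{Dvoretzky}
A.~Dvoretzky, Some results on convex bodies and Banach spaces, in: Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 123--160.

\bibitem{GiM}
A.~Giannopoulos and V.~Milman, Extremal problems and isotropic positions of convex bodies, Israel J. Math. {\bf 117} (2000), 29--60.

\bibitem{Gordon}
Y.~Gordon, Some inequalities for Gaussian processes and applications, Israel J. Math. {\bf 50} (1985), 265--289.

\bibitem{GrM}
M.~Gromov and V.~Milman, A topological application of the isoperimetric inequality, Amer. J. Math. {\bf 105} (1983), 843--854.

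\bibitem{Janson}
S.~Janson, {\it Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{KKL}
J.~Kahn, G.~Kalai and N.~Linial, The influence of variables on Boolean functions, in: Proc. 29th FOCS (1988), 68--80.

\bibitem{KM}
B.~Klartag and S.~Moshe, A polynomial bound in Dvoretzky's theorem, arXiv:2610.03204.

\bibitem{LT}
M.~Ledoux and M.~Talagrand, {\it Probability in Banach Spaces}, Springer, 1991.

\bibitem{Milman}
V.~Milman, A new proof of A.~Dvoretzky's theorem on cross-sections of convex bodies,
Funkcional. Anal. i Prilo\v{z}en. {\bf 5} (1971), no.~4, 28--37.

\bibitem{Nelson}
E.~Nelson, The free Markoff field, J. Funct. Anal. {\bf 12} (1973), 211--227.

\bibitem{PV}
G.~Paouris and P.~Valettas, Dichotomies, structure, and concentration in normed spaces,
Adv. Math. {\bf 332} (2018), 438--464; arXiv:1708.05149.

\bibitem{Schechtman89}
G.~Schechtman, A remark concerning the dependence on $\varepsilon$ in Dvoretzky's theorem,
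in: Lecture Notes in Math. {\bf 1376}, Springer, 1989, 274--277.

\bibitem{Schechtman07}
G.~Schechtman, The random version of Dvoretzky's theorem in $\ell_\infty^n$,
in: Lecture Notes in Math. {\bf 1910}, Springer, 2007, 265--270.

\bibitem{Talagrand}
M.~Talagrand, On Russo's approximate zero-one law, Ann. Probab. {\bf 22} (1994), 1576--1587.

\bibitem{Tanguy}
K.~Tanguy, Some superconcentration inequalities for extrema of stationary Gaussian processes, arXiv:1503.06563.

\bibitem{T14}
K.~Tikhomirov, The randomized Dvoretzky's theorem in $\ell_\infty^n$ and the $\chi$-distribution,
in: Lecture Notes in Math. {\bf 2116}, Springer, 2014, 455--463.

\bibitem{T}
K.~Tikhomirov, Superconcentration, and randomized Dvoretzky's theorem for spaces with $1$-unconditional bases,
J. Funct. Anal. {\bf 274} (2018), 121--151; arXiv:1702.00859.

\end{thebibliography}

\end{document}
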